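\documentclass{amsart}

\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{discussion}[subsection]{}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}

\numberwithin{equation}{subsection}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\kosobj}[2]{#1/\!\!/#2}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\rank}{rank}
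\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sq}{Sq}

\title[Category of blow-ups and Koszul objects]{Lusternik--Schnirelmann category of blow-ups and Koszul objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lusternik--Schnirelmann category, birational morphism, Koszul object, Thom spectrum, zero locus}
\subjclass[2020]{55M30 (primary), 14E05, 14F45, 57R90}

\begin{document}

\begin{abstract}
We study the Lusternik--Schnirelmann category under birational morphisms. For every $n \geq 3$ we construct a smooth complex projective $n$-fold of category $2n-1$ whose blow-up along a smooth subvariety of codimension two has category $n+1$. This settles, in the negative, the birational case of Rudyak's conjecture. The dimension bound and the value $2n-1$ are optimal. The proof identifies the effect of the blow-up on a Thom spectrum with the formation of a Koszul object.
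\end{abstract}

\maketitle

\section{Introduction}

The Lusternik--Schnirelmann category $\cat X$ of a space $X$ is the least $c$ such that $X$ is covered by $c+1$ open sets, each contractible in $X$. It is used in critical point theory, in homotopy theory and in the study of the topology of algebraic varieties. A smooth complex projective variety of dimension $n$ has category between $n$ and $2n$. The lower value is attained by simply connected varieties and the upper value by aspherical ones.

A map $f \colon M \to N$ of degree one between closed oriented manifolds is injective on cohomology with any coefficients, so every cup-length estimate for $\cat N$ also applies to $\cat M$. Rudyak \cite{Rud99} conjectured that $\cat M \geq \cat N$. He proved this for stably parallelizable manifolds in a range of dimensions, and later for manifolds of dimension at most four \cite{Rud17}. Dranishnikov and Scott \cite{DSc20} treat normal maps in a range of dimensions, and Dranishnikov and Kundu \cite{DK25} treat simply connected spin manifolds of dimension at most eight. A possible route to a smooth counterexample is proposed in \cite{Dra15}.

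Algebraic geometry has its own supply of maps of degree one, namely the birational morphisms between smooth projective varieties. In \cite[Section~1]{DK25} this is singled out as perhaps the most interesting case of the conjecture, and it is left open. The blow-up of a point is a connected sum, a case studied in \cite{DSa20}. We show that the birational case fails for a single blow-up along a smooth center, and that the category can drop almost by half.

\begin{introthm} \label{intro:main}
For every $n \geq 3$ there are a smooth complex projective variety $N$ of dimension $n$ and a smooth subvariety of codimension two whose blow-up $M \to N$ satisfies
\begin{equation*}
\cat M = n+1 \quad\text{and}\quad \cat N = 2n-1 .
\end{equation*}
Moreover, $N$ has ample canonical bundle and fundamental group $(\BZ/4)^{2n-1}$.
\end{introthm}

This is proved as Theorem~\ref{main}. There are no counterexamples with $n \leq 2$, none with $\cat N = 2n$, and no simply connected ones; see Remark~\ref{sharp}. In particular, the birational case of the conjecture holds in complex dimension $n$ if and only if $n \leq 2$.

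Our approach comes from the work of Letz and Stephan \cite{LS24} on generation time in triangulated categories. They show that the number of steps in a filtration behaves additively under biexact functors. They then view a Koszul object as the product with a two-step object, so that killing an endomorphism of the unit costs only one step. We apply this way of counting to bordism classes. A class in a Thom spectrum over a space $Y$ has a \emph{level}, the least category of a complex over $Y$ that carries it. Level is subadditive under smash products; here the unstable counterpart of their inequality is the classical product inequality for category. The Koszul object $\kosobj{Y^\xi}{\eta}$ on the Hopf element $\eta$ is a Thom spectrum over $Y \times \BP^1$. The link with birational geometry is that this $\BP^1$ can be taken to be the parameter space of a pencil.

To state the resulting inequality, let $E$ be a vector bundle on $Y$. We write $z(E)$ for the bordism class of the zero locus of a transverse section. It is an element in the homotopy of the Thom spectrum of $E - TY$. We write $\kappa z(E)$ for its image in the Koszul object on $\eta$.

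\begin{introthm} \label{intro:koszul}
Let $Y$ be a smooth projective variety with finite fundamental group, $H$ a very ample line bundle, and $E$ an algebraic vector bundle with $n = \dim Y - \rank E \geq 3$. Let $D$ be sufficiently divisible, $N$ the zero locus of a general section of $E \otimes H^D$, and $M$ the blow-up of $N$ along the base locus of a general pencil in $|H^D|$. Then
\begin{equation*}
\cat M \leq \max\{n+1, \level(\kappa z(E))\} .
\end{equation*}
\end{introthm}

See Theorem~\ref{koszul_bound} for this result. The difficulty in the algebraic setting is that one cannot do surgery on a variety. We twist by $H^D$ instead. The twist makes the zero locus highly connected over $Y$, and by Proposition~\ref{congruence} it changes the bordism class only by a multiple of a prescribed integer. In Section~\ref{sec:examples} we start from a product of elliptic curves, whose Lie framing supplies a factor $\eta$. This factor forces $\cat N$ to be large, and it disappears in the Koszul object.

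Several ingredients have antecedents. That $\eta$ can obstruct the compression of an inessential spin manifold to a skeleton, and that the non-spin case behaves differently, is known from work on macroscopic dimension \cite{Bol06,BD16}. The parity of a theta characteristic on a zero locus is the invariant of Atiyah and Rees \cite{AR76}. The use of normal bordism, and of divisibility to remove torsion from the bordism class of a complete intersection, goes back to Kreck and Traving; see \cite{Kre99}.

\section{Level of bordism classes} \label{sec:level}

In this section we bound the category of a manifold in terms of its bordism class over a highly connected approximation. Spaces have the homotopy type of CW complexes, manifolds are smooth, and varieties are defined over $\mathbb{C}$. A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

\begin{discussion} \label{cat_facts}
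For a connected space $Y$ let $G_c(Y) \to Y$ be the $c$th Ganea fibration. It is natural in pointed spaces. Its fiber is the join of $c+1$ copies of $\Omega Y$, which is $(c-1)$-connected. We use the following standard facts about connected complexes; see \cite[Chapters~1 and~2]{CLOT03}.
\begin{enumerate}
\item \label{cat:ganea} One has $\cat X \leq c$ if and only if $G_c(X) \to X$ has a section. In this case every map $X \to Y$ lifts to $G_c(Y)$.
\item \label{cat:dim} One has $\cat X \leq \dim X$, and $\cat X \leq \frac{1}{2} \dim X$ if $X$ is simply connected.
\item \label{cat:product} One has $\cat (X \times X') \leq \cat X + \cat X'$.
\item \label{cat:cup} If $\cat X \leq c$, then every product of $c+1$ cohomology classes of positive degree vanishes.
\item \label{cat:skeleton} If $\cat X \leq c$ and $G$ is a discrete group, then every map $X \to BG$ is homotopic to a map into the skeleton $BG^{(c)}$. This follows from (\ref{cat:ganea}), since $G_c(BG)$ has the homotopy type of a complex of dimension at most $c$.
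\end{enumerate}
\end{discussion}

\begin{discussion} \label{thom}
Let $\xi$ be a virtual complex vector bundle on a connected finite complex $Y$. We write $Y^\xi$ for its Thom spectrum, shifted so that the Thom class has degree zero. For a map $K \to Y$ we write $K^\xi$ for the Thom spectrum of the pullback. The groups $\pi_k(Y^\xi)$ are finitely generated.

A \emph{normal map} to $(Y,\xi)$ is a map $g \colon M \to Y$ from a compact manifold, together with a stable isomorphism of real bundles between the normal bundle of $M$ and $g^*\xi$. By the Pontryagin--Thom theorem, $\pi_k(Y^\xi)$ is the bordism group of normal maps from closed $k$-manifolds. We denote the class of such a map by $[M]$. It lies in the image of $\pi_k(M^\xi)$.

A stable fiber homotopy equivalence between $\xi$ and $\xi'$ induces equivalences $K^\xi \simeq K^{\xi'}$, naturally in $K \to Y$. For external sums one has $(Y \times Y')^{\xi \boxplus \xi'} \simeq Y^\xi \wedge Y'^{\xi'}$.
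\end{discussion}

\begin{definition}
The \emph{level} of $z \in \pi_k(Y^\xi)$ is the least $c$ for which there is a map $K \to Y$ from a finite complex such that every component of $K$ has category at most $c$, and $z$ lies in the image of $\pi_k(K^\xi)$.
\end{definition}

By \ref{thom}, level is preserved by stable fiber homotopy equivalences.

\begin{lemma} \label{level_rules}
Let $z, z_1 \in \pi_k(Y^\xi)$ and $z' \in \pi_l(Y'^{\xi'})$. Then
\begin{enumerate}
\item $\level(z) \leq k$,
\item $\level(z + z_1) \leq \max\{\level(z), \level(z_1)\}$, and
\item $\level(z \wedge z') \leq \level(z) + \level(z')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $z$ comes from the $k$-skeleton of $Y$, so (1) follows from \ref{cat_facts}(\ref{cat:dim}). For (2) take the disjoint union of the two complexes. For (3) take their product and use \ref{cat_facts}(\ref{cat:product}).
\end{proof}

\begin{remark}
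Suppose $K$ and $K'$ are built by successively attaching cones, with stages $K_i$ and $K'_j$. Then the product inequality can be seen from the filtration of $K \times K'$ by the unions of $K_i \times K'_j$ over $i+j=k$. This is the filtration by iterated homotopy pushouts that is used for biexact functors in \cite{LS24}.
\end{remark}

When the fundamental group is finite, the first bound can be halved at the price of an integer multiple.

\begin{lemma} \label{multiples}
Suppose $\pi_1(Y)$ is finite and $k \geq 1$. Then there is an integer $t \geq 1$ such that $\level(tz) \leq k$ for all $z \in \pi_{2k}(Y^\xi)$.
\end{lemma}
\begin{proof}
Let $K$ be the $2k$-skeleton of the universal cover of $Y$. It is a simply connected finite complex, so $\cat K \leq k$. The map $H_{2k}(K;\BQ) \to H_{2k}(Y;\BQ)$ is surjective by a transfer argument. By the Thom isomorphism and the rational Hurewicz theorem, the cokernel of $\pi_{2k}(K^\xi) \to \pi_{2k}(Y^\xi)$ is a torsion group. It is finitely generated, and we take $t$ to be its order.
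\end{proof}

\begin{discussion} \label{surgery}
We need surgery below the middle dimension in the following form; see \cite[Theorem~1.2]{Wal99}. Given a normal map to $(Y,\xi)$ from a compact manifold of dimension at least $2n$, finitely many surgeries in the interior turn it into an $n$-connected normal map. The boundary is not changed.
\end{discussion}

\begin{proposition} \label{cat_from_level}
Let $n \geq 3$, and let $g \colon M \to Y$ be an $n$-connected normal map to $(Y,\xi)$ from a closed manifold of dimension $2n$. Then
\begin{equation*}
\cat M \leq \max\{n+1, \level([M])\} .
\end{equation*}
\end{proposition}
\begin{proof}
Let $c$ be the right-hand side. We first lift $g$ to $G_c(Y)$. By the definition of level, $g$ is normally bordant to a map $M_0 \to Y$ that factors through a complex whose components have category at most $c$. Hence $M_0 \to Y$ lifts to $G_c(Y)$. Let $W \to Y$ be a normal bordism between $M_0$ and $M$. By \ref{surgery} we may assume that it is $n$-connected. Then $\pi_j(M) \to \pi_j(W)$ is bijective for $j \leq n-1$, so $H_j(W,M;A) = 0$ for $j \leq n-1$ and every local system $A$.

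Let $F$ be the fiber of $G_c(Y) \to Y$. The obstructions to extending the lift from $M_0$ to $W$ lie in the groups
\begin{equation*}
H^i(W,M_0;\pi_{i-1}F) \cong H_{2n+1-i}(W,M;\pi_{i-1}F) .
\end{equation*}
For $i \leq c$ the coefficients vanish. For $i \geq c+1$ one has $2n+1-i \leq n-1$, so the group vanishes as well. Thus the lift extends, and its restriction to $M$ gives a section of $g^*G_c(Y) \to M$.

Now we compare the fibrations $G_c(M)$ and $g^*G_c(Y)$ over $M$, as in \cite{DKR08}. On fibers the natural map between them is the join of $c+1$ copies of the $(n-1)$-connected map $\Omega g$. Joining a map with the identity of a non-empty space raises its connectivity by one. So the map on fibers is a composite of $c+1$ maps, each of which is $(n-1+c)$-connected. Since $n-1+c \geq 2n = \dim M$, the section lifts up to homotopy to $G_c(M)$. Hence $\cat M \leq c$.
\end{proof}

\section{Zero loci of twisted vector bundles} \label{sec:zero}

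We examine what happens to the zero locus of a section when the bundle is twisted by a high power of a line bundle. A statement holds for \emph{sufficiently divisible} $D$ if it holds for all positive multiples of some positive integer.

\begin{discussion} \label{euler}
Let $Y$ be a connected compact complex manifold and $E$ a complex vector bundle on $Y$. Set $n = \dim Y - \rank E$, where dimension and rank are complex. The zero locus $Z$ of a smooth section that is transverse to the zero section has stable normal bundle $(E - TY)|_Z$. Thus it defines a class
\begin{equation*}
z(E) \coloneqq [Z] \in \pi_{2n}(Y^{E-TY}) .
\end{equation*}

We recall its description by an Euler class; see \cite{CJ98,MS06} for fiberwise stable homotopy theory. Let $S^E$ be the parametrized spectrum over $Y$ given by the one-point compactifications of the fibers. Let $\pi^0(Y;S^E)$ be the group of homotopy classes of fiberwise stable maps $S^0 \to S^E$. Such a map $u$ induces a map of Thom spectra, which carries the fundamental class $[Y]$ in the homotopy of $Y^{-TY}$ to a class $u \cap [Y] \in \pi_{2n}(Y^{E-TY})$. This construction is additive in $u$ and compatible with stable fiber homotopy equivalences. The zero section defines the Euler class $e(E) \in \pi^0(Y;S^E)$, and
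\begin{equation*}
z(E) = e(E) \cap [Y] .
\end{equation*}
In particular, $z(E)$ does not depend on the section. For external sums one has $z(E \boxplus E') = z(E) \wedge z(E')$.
\end{discussion}

Let $p_D \colon \BP^k \to \BP^k$ be the map raising all homogeneous coordinates to the $D$th power. It satisfies $p_D^* \CO(1) = \CO(D)$ and $p_D p_{D'} = p_{DD'}$.

\begin{lemma} \label{power_map}
Let $T$ be a space whose homotopy groups are finite at every base point, and let $\varphi \colon \BP^k \to T$ be a map. Then $\varphi p_D$ is null-homotopic for sufficiently divisible $D$.
\end{lemma}
\begin{proof}
The maps $p_D$ preserve the coordinate subspaces $\BP^i$. Suppose inductively that $\varphi p_D$ is null-homotopic on $\BP^{i-1}$. Its restriction to $\BP^i$ then factors up to homotopy through a map $x \colon \BP^i/\BP^{i-1} = S^{2i} \to T$. On this sphere $p_{D'}$ induces a map of degree $(D')^i$. So $\varphi p_{DD'}$ is null-homotopic on $\BP^i$ if $D'$ is the order of $x$. After $k$ steps we have found one suitable $D$, and all its multiples are suitable too.
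\end{proof}

\begin{proposition} \label{congruence}
Let $Y$ and $E$ be as in \ref{euler}, let $H$ be a complex line bundle on $Y$, and let $t \geq 1$. For sufficiently divisible $D$ there is a stable fiber homotopy equivalence between $E \otimes H^D$ and $E$ under which
\begin{equation*}
z(E \otimes H^D) - z(E) \in t \cdot \pi_{2n}(Y^{E-TY}) .
\end{equation*}
\end{proposition}
\begin{proof}
Let $r = \rank E$, and write $L/t$ for the cone of multiplication by $t$ on a spectrum $L$. Let $X$ be the classifying space of pairs $(L,u)$, where $L$ is a spectrum equivalent to $\Sigma^{2r}\BS$ and $u$ is a point of $\Omega^\infty(L/t)$. It is the total space of a fibration
\begin{equation*}
\Omega^\infty(\Sigma^{2r}\BS/t) \to X \to B\mathrm{GL}_1(\BS) .
\end{equation*}
By Serre's finiteness theorem the fiber and the base have finite homotopy groups, and hence so does $X$. Since $Y$ has the homotopy type of a finite complex, $\Map(Y,X)$ has finite homotopy groups as well.

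A complex vector bundle $V$ of rank $r$ on a space $B$ determines a map $B \to X$, classifying $S^V$ together with the reduction of $e(V)$ modulo $t$. This is compatible with pullback. Choose $h \colon Y \to \BP^k$ with $h^*\CO(1) \cong H$. The bundle $E \boxtimes \CO(1)$ on $Y \times \BP^k$ determines a map $\varphi \colon \BP^k \to \Map(Y,X)$. The maps $Y \to X$ determined by $E \otimes H^D$ and by $E$ are
\begin{equation*}
y \mapsto \varphi(p_D h(y))(y) \quad\text{and}\quad y \mapsto \varphi(\ast)(y) ,
\end{equation*}
respectively. By Lemma~\ref{power_map} they are homotopic for sufficiently divisible $D$.

A homotopy provides an equivalence $S^{E \otimes H^D} \simeq S^E$ under which the two Euler classes have the same image in $\pi^0(Y;S^E/t)$. Their difference therefore lies in $t \cdot \pi^0(Y;S^E)$. It remains to apply $- \cap [Y]$.
\end{proof}

The next lemma is a known form of the Lefschetz theorem. We include the argument, due to Bott \cite{Bot59} and Griffiths \cite{Gri69}, because we need the statement for homotopy groups.

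\begin{lemma} \label{lefschetz}
Let $Y$ be a smooth projective variety, $H$ a very ample line bundle, and $V$ an algebraic vector bundle such that $V \otimes H^{-1}$ is globally generated. Suppose $n = \dim Y - \rank V \geq 1$. Then a general section $s$ of $V$ is transverse to the zero section, and the inclusion of its zero locus $N$ into $Y$ is $n$-connected.
\end{lemma}
\begin{proof}
Transversality is Bertini's theorem, as $V$ is globally generated. The bundle $V$ is a quotient of a direct sum of copies of $H$. So it has a hermitian metric whose curvature $\Theta$ is positive in the sense of Griffiths. On $Y \setminus N$ the Levi form of $\psi = \log |s|^2$ is
\begin{equation*}
v \mapsto - \frac{\langle \Theta(v,\bar v)s,s\rangle}{|s|^2} + \frac{|\nabla_v s|^2 |s|^2 - |\langle \nabla_v s,s\rangle|^2}{|s|^4} .
\end{equation*}
The second summand vanishes when $\nabla_v s$ is proportional to $s$. Such vectors form a complex subspace of dimension at least $n+1$, and on it the Levi form is negative definite.

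For small $\varepsilon$ the set $\{|s| \leq \varepsilon\}$ is a tubular neighborhood of $N$. On the compact set $\{|s| \geq \varepsilon\}$ we perturb $\psi$, away from the boundary, to a Morse function. If the perturbation is $C^2$-small, the Levi form is still negative definite on a complex subspace of dimension $n+1$ at each point. At a critical point the real Hessian $q$ satisfies $q(v) + q(iv) < 0$ for non-zero $v$ in this subspace. A real subspace $U$ of it on which $q \geq 0$ thus has $U \cap iU = 0$, and so has real dimension at most $n+1$. Hence every critical point has index at least $n+1$. It follows that $Y$ is obtained from the tubular neighborhood by attaching cells of dimension at least $n+1$.
\end{proof}

\section{Koszul objects and blow-ups} \label{sec:koszul}

We now prove Theorem~\ref{intro:koszul}, together with a lower bound for the category before blowing up.

\begin{discussion} \label{koszul}
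Let $\eta \in \pi_1(\BS)$ be the Hopf element. The \emph{Koszul object} of $\eta$ on a spectrum $X$ is the cone of $\eta \colon \Sigma X \to X$, that is
\begin{equation*}
\kosobj{X}{\eta} = X \wedge (\kosobj{\BS}{\eta}) .
\end{equation*}
Let $\iota \in \pi_0(\kosobj{\BS}{\eta})$ be the class of the bottom cell, and set $\kappa x = x \wedge \iota$ for $x \in \pi_*(X)$. Since $\eta \iota = 0$, the map $\kappa$ annihilates all multiples of $\eta$.

The virtual bundle $\zeta = \CO(1) - T\BP^1$ on $\BP^1$ has odd first Chern class. So $\Sq^2$ is non-zero on its Thom class, and the two-cell spectrum $(\BP^1)^\zeta$ is $\kosobj{\BS}{\eta}$. A non-zero section of $\CO(1)$ vanishes at one point, so $z(\CO(1)) = \iota$, and this class has level zero. Consequently
\begin{equation} \label{eq:koszul}
\kosobj{Y^{E-TY}}{\eta} \simeq (Y \times \BP^1)^{(E-TY) \boxplus \zeta} \quad\text{and}\quad \kappa z(E) = z(E \boxplus \CO(1)) .
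\end{equation}
We measure the level of $\kappa z(E)$ over $Y \times \BP^1$ by means of this identification.
\end{discussion}

\begin{discussion} \label{setup}
For the rest of this section let $Y$ be a smooth projective variety with finite fundamental group $G$, let $H$ be a very ample line bundle, and let $E$ be an algebraic vector bundle with $n = \dim Y - \rank E \geq 3$.

Let $D$ be so large that $E \otimes H^{D-1}$ is globally generated. Let $N$ be the zero locus of a general section $s$ of $E \otimes H^D$. By Lemma~\ref{lefschetz} it is a smooth connected $n$-fold, and $N \to Y$ is $n$-connected. Two general sections $s_0$ and $s_1$ of $H^D$ cut out transversely a smooth subvariety of codimension two in $N$. The blow-up of $N$ along this subvariety is
\begin{equation*}
M = \{(x,[\lambda:\mu]) \in N \times \BP^1 \mid \lambda s_0(x) + \mu s_1(x) = 0\} .
\end{equation*}
This is a smooth ample divisor in $N \times \BP^1$. By the Lefschetz hyperplane theorem $M \to N \times \BP^1$ is $n$-connected. Hence so is $M \to Y \times \BP^1$.
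\end{discussion}

\begin{theorem} \label{koszul_bound}
In the setting of \ref{setup}, for sufficiently divisible $D$ one has
\begin{equation*}
\cat M \leq \max\{n+1, \level(\kappa z(E))\} .
\end{equation*}
\end{theorem}
\begin{proof}
Set $Y' = Y \times \BP^1$ and $E' = E \boxplus \CO(1)$, and denote the pullback of $H$ to $Y'$ again by $H$. The pair $(s, \lambda s_0 + \mu s_1)$ is a section of $E' \otimes H^D$. It is transverse to the zero section, and its zero locus is $M$. Thus $M \to Y'$ is an $n$-connected normal map with $[M] = z(E' \otimes H^D)$.

By Lemma~\ref{multiples} there is $t \geq 1$ such that $\level(ty) \leq n$ for all $y \in \pi_{2n}(Y'^{E'-TY'})$. This integer does not depend on $D$. By Proposition~\ref{congruence} and \eqref{eq:koszul}, for sufficiently divisible $D$ a stable fiber homotopy equivalence carries $[M]$ to a class of the form $\kappa z(E) + ty$. So Lemma~\ref{level_rules} gives
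\begin{equation*}
\level([M]) \leq \max\{n, \level(\kappa z(E))\} ,
\end{equation*}
and the claim follows from Proposition~\ref{cat_from_level}.
\end{proof}

\begin{discussion} \label{spin_class}
Suppose $\xi = E - TY$ is equipped with a spin structure. Then every normal map to $(Y,\xi)$ has a spin manifold as its source. This gives homomorphisms $\pi_*(K^\xi) \to \Omega^{\Spin}_*(K)$, natural in $K \to Y$. We choose a model of $BG$ with finite skeleta and use the classifying map $Y \to BG$ to obtain
\begin{equation*}
\theta_c \colon \pi_{2n}(Y^\xi) \to \Omega^{\Spin}_{2n}(Y) \to \Omega^{\Spin}_{2n}(BG,BG^{(c)}) .
\end{equation*}
\end{discussion}

\begin{proposition} \label{lower_bound}
If $\theta_c(z(E)) \neq 0$, then $\cat N > c$ for sufficiently divisible $D$.
\end{proposition}
\begin{proof}
The target of $\theta_c$ is finitely generated. So there is $t \geq 1$ such that $\theta_c(z(E))$ is not divisible by $t$. By Proposition~\ref{congruence}, for sufficiently divisible $D$ a stable fiber homotopy equivalence carries $[N] = z(E \otimes H^D)$ to a class $z(E) + ty$ in $\pi_{2n}(Y^\xi)$. By \ref{thom} this class lies in the image of $\pi_{2n}(N^\xi)$. Hence its image in $\Omega^{\Spin}_{2n}(Y)$ comes from $\Omega^{\Spin}_{2n}(N)$.

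If $\cat N \leq c$, then $N \to BG$ deforms into $BG^{(c)}$ by \ref{cat_facts}(\ref{cat:skeleton}). Therefore $\theta_c(z(E) + ty) = 0$, which contradicts the choice of $t$.
\end{proof}

\section{Examples} \label{sec:examples}

We construct $Y$ and $E$ so that $z(E)$ is represented by a product of elliptic curves. The factors of $Y$ are threefolds of Godeaux--Serre type \cite{Ser58}, chosen to contain a given curve.

\subsection{Elliptic curves in threefolds}

Fix an elliptic curve $C$.

\begin{lemma} \label{threefold}
Let $\rho \colon \pi_1(C) \to A$ be a surjection onto a non-trivial finite abelian group, and let $d \geq 1$. There is a smooth projective threefold $Q$ containing $C$ such that $\pi_1(Q) \cong A$ and the inclusion induces $\rho$. If $A$ is cyclic, one can arrange that the class of $C$ in $H_2(Q;\BZ)$ is divisible by $d$.
\end{lemma}
\begin{proof}
Let $\tilde{C} \to C$ be the covering defined by $\rho$. Choose a line bundle $\Lambda$ on $C$ whose degree $k$ is at least $4$ and divisible by $d$. Its pullback to $\tilde{C}$ is very ample and $A$-linearized. The space $V$ of sections of the pullback is the direct sum of the spaces $H^0(C,\Lambda \otimes L_\chi)$, where $L_\chi$ is the flat line bundle of a character $\chi$ of $A$. By Riemann--Roch, $V$ is a sum of $k$ copies of the regular representation. We obtain an equivariant embedding $\tilde{C} \subset \BP(V)$.

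The eigenspaces of a non-trivial element of $A$ have dimension at most $k|A|/2$. So its fixed locus in $\BP(V)$ has codimension at least $k|A|/2 \geq 4$. Let $X = \BP(V)/A$, and let $S \subset X$ be the image of the points with non-trivial stabilizer. Then $X \setminus S$ is smooth and contains $C$. The bundle $\CO(|A|)$ descends to an ample line bundle on $X$. Let $B$ be a power of it such that $\CI_C \otimes B$ is globally generated.

Set $r = \dim X - 3$, and let $Q$ be the common zero scheme of $r$ general sections of $\CI_C \otimes B$. Since $\dim S < r$, it misses $S$. By Bertini's theorem it is smooth of dimension three away from $C$. Along $C$ the differentials of the equations are $r$ general sections of the globally generated bundle $(\CI_C/\CI_C^2) \otimes B$ of rank $r+2$. Such sections become dependent only in codimension three, hence nowhere on the curve $C$. Thus $Q$ is a smooth threefold.

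Its preimage $\tilde{Q} \subset \BP(V)$ is a smooth complete intersection threefold on which $A$ acts freely. By the Lefschetz theorem $\tilde{Q}$ is simply connected and $\pi_2(\tilde{Q}) \cong \pi_2(\BP(V))$. So $\pi_1(Q) \cong A$. The inclusion of $C$ induces $\rho$, because the preimage of $C$ is $\tilde{C}$.

The bundle $\CO(1)$ on $\tilde{Q}$ descends to a line bundle on $Q$ that restricts to $\Lambda$. Together with the covering it defines a map $Q \to BA \times \BP^\infty$. This map is bijective on $\pi_1$ and $\pi_2$, and the target has trivial $\pi_3$. So it is an isomorphism on $H_2$. If $A$ is cyclic, then $H_2(BA \times \BP^\infty;\BZ) \cong \BZ$, and the class of $C$ corresponds to $k$.
\end{proof}

\begin{discussion} \label{serre}
We use the Hartshorne--Serre correspondence; see \cite[Theorem~1.1]{Arr07}. Let $Z$ be a smooth subvariety of codimension two in a smooth variety $X$. Suppose the determinant of its normal bundle extends to a line bundle $L$ on $X$ with $H^2(X,L^{-1}) = 0$. Then $Z$ is the zero scheme of a section of a rank two vector bundle with determinant $L$.

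This applies to $C \subset Q$ as in Lemma~\ref{threefold} with $L = K_Q^{-1}$. Indeed, $K_C$ is trivial, and $H^2(Q,K_Q)$ is dual to $H^1(Q,\CO_Q)$, which vanishes as $\pi_1(Q)$ is finite. We obtain a rank two bundle $F$ on $Q$ with
\begin{equation*}
\det F \cong K_Q^{-1} \quad\text{and}\quad z(F) = [C] \in \pi_2(Q^{F-TQ}) .
\end{equation*}
\end{discussion}

\begin{lemma} \label{curve_class}
If the homology class of $C$ in $Q$ is divisible by $d$, then
\begin{equation*}
z(F) = d\beta + \eta\gamma
\end{equation*}
for some $\beta \in \pi_2(Q^{F-TQ})$ and $\gamma \in \pi_1(Q^{F-TQ})$.
\end{lemma}
\begin{proof}
The bundle $F - TQ$ has trivial determinant. So it is spin, and its underlying real bundle is stably trivial over the $3$-skeleton of $Q$. In degrees at most two the homotopy groups of $Q^{F-TQ}$ are therefore those of $\Sigma^\infty Q_+ \simeq \BS \vee \Sigma^\infty Q$. We have $\pi_2(\BS) = \eta \pi_1(\BS)$, and $\Sigma^\infty Q$ is $0$-connected. Whitehead's exact sequence for $\Sigma^\infty Q$ thus yields an exact sequence
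\begin{equation*}
\pi_1(Q^{F-TQ}) \xrightarrow{\eta} \pi_2(Q^{F-TQ}) \to H_2(Q;\BZ) \to 0 .
\end{equation*}
The class $z(F)$ maps to the homology class of $C$, and the claim follows.
\end{proof}

\subsection{The construction} \label{construction}

Let $n \geq 3$. We identify $C$ with $S^1 \times S^1$ as a Lie group, and make the following choices in this order.
\begin{enumerate}
\item Let $Q$ and $F$ be given by Lemma~\ref{threefold} and \ref{serre} for the reduction map $\BZ^2 \to (\BZ/4)^2$. Let $Y_0$ be the product of $n-1$ copies of $Q$, and $E_0$ the external sum of $n-1$ copies of $F$.
\item Using Lemma~\ref{multiples}, choose $d \geq 1$ with $\level(d \cdot z(E_0)) \leq n-1$.
\item Let $Q'$ and $F'$ be given by Lemma~\ref{threefold} and \ref{serre} for this $d$ and for the map $\BZ^2 \to \BZ/4$ that reduces the first coordinate.
\end{enumerate}
We set
\begin{equation*}
Y = Y_0 \times Q' \quad\text{and}\quad E = E_0 \boxplus F' .
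\end{equation*}
Then $\dim Y = 3n$ and $\rank E = 2n$, and the fundamental group of $Y$ is $G = (\BZ/4)^{2n-1}$. The class $z(E)$ is represented by $Z = C^n$. A holomorphic isomorphism $\det E \cong K_Y^{-1}$ gives $E - TY$ a special unitary structure, and hence a spin structure.

\begin{lemma} \label{level_small}
One has $\level(\kappa z(E)) \leq n+1$.
\end{lemma}
\begin{proof}
Write $z(F') = d\beta + \eta\gamma$ as in Lemma~\ref{curve_class}. Since $\eta\iota = 0$, we get
\begin{equation*}
\kappa z(E) = z(E_0) \wedge (d\beta + \eta\gamma) \wedge \iota = (d \cdot z(E_0)) \wedge \beta \wedge \iota .
\end{equation*}
The three factors have level at most $n-1$, $2$ and $0$, respectively. Now apply Lemma~\ref{level_rules}(3).
\end{proof}

\begin{lemma} \label{theta_nonzero}
One has $\theta_{2n-2}(z(E)) \neq 0$.
\end{lemma}
\begin{proof}
We first identify the spin structure on $Z$. The normal structure comes from the exact sequence of holomorphic bundles
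\begin{equation*}
0 \to TZ \to TY|_Z \to E|_Z \to 0 .
\end{equation*}
So the trivialization of $\det(E - TY)$ induces a holomorphic trivialization of $K_Z$. Any such trivialization is translation invariant. Hence $Z$ carries the spin structure of its Lie framing, which is the product of the Lie framings of $2n$ circles.

Set $r = 2n-1$. By construction, the map $Z \to BG$ factors up to homotopy through the projection $Z \to T^r$ that forgets the last circle. The resulting map $T^r \to BG$ induces the reduction $\BZ^r \to (\BZ/4)^r$. The circle with its Lie framing represents $\eta$. With $X = BG/BG^{(r-1)}$ we conclude that
\begin{equation*}
\theta_{2n-2}(z(E)) = \eta x \quad\text{where}\quad x = [T^r] \in \pi_r(\MSpin \wedge X) .
\end{equation*}

Let $a_1, \ldots, a_r \in H^1(BG;\BF_2)$ be the standard generators and $a$ their product. Each $a_i$ lifts to a class with coefficients in $\BZ/4$, so $\Sq^1 a_i = 0$. By the Cartan formula $\Sq^2 a = 0$. The class $a$ is the image of some $\bar{a} \in H^r(X;\BF_2)$. Since $H^{r+2}(X;\BF_2) \to H^{r+2}(BG;\BF_2)$ is bijective, we also have $\Sq^2 \bar{a} = 0$. The Thom class $U$ of $\MSpin$ is annihilated by $\Sq^1$ and $\Sq^2$. Thus $w = U \wedge \bar{a}$ satisfies
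\begin{equation*}
\Sq^2 w = 0 \quad\text{and}\quad \langle w, x \rangle = \langle a, [T^r] \rangle = 1 .
\end{equation*}
If $\eta x = 0$, then $x$ extends to a map $\Sigma^r(\kosobj{\BS}{\eta}) \to \MSpin \wedge X$. The pullback of $w$ is the generator in degree $r$, on which $\Sq^2$ is non-zero. This is a contradiction.
\end{proof}

\begin{theorem} \label{main}
Let $Y$ and $E$ be as in \ref{construction}, let $H$ be a very ample line bundle on $Y$, and let $f \colon M \to N$ be the blow-up from \ref{setup}. For sufficiently divisible $D$ one has
\begin{equation*}
\cat M = n+1 \quad\text{and}\quad \cat N = 2n-1 .
\end{equation*}
Moreover, $K_N$ is ample and $\pi_1(N) \cong (\BZ/4)^{2n-1}$.
\end{theorem}
\begin{proof}
Theorem~\ref{koszul_bound} and Lemma~\ref{level_small} give $\cat M \leq n+1$. Proposition~\ref{lower_bound} and Lemma~\ref{theta_nonzero} give $\cat N \geq 2n-1$.

For the reverse bound on $M$, pick a non-zero class in $H^1(-;\BF_2)$ of each of the $n$ factors of $Y$. Their product is non-zero in $H^n(Y \times \BP^1;\BF_2)$. It remains non-zero on $M$, because $M \to Y \times \BP^1$ is $n$-connected. By Poincar\'e duality it has a non-zero product with another class of degree $n$. So $\cat M \geq n+1$ by \ref{cat_facts}(\ref{cat:cup}).

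For the reverse bound on $N$, note that the fiber of $G_{2n-1}(N) \to N$ is $(2n-2)$-connected. The only obstruction to a section is therefore the primary one, a class in $H^{2n}(N)$ with local coefficients. Its pullback along $f$ vanishes, since $\cat M \leq 2n-1$. As $f$ has degree one, $f^*$ is injective with any local coefficients by Poincar\'e duality. So the obstruction vanishes and $\cat N \leq 2n-1$.

Finally, $\pi_1(N) \cong \pi_1(Y)$ by Lemma~\ref{lefschetz}. The adjunction formula shows that $K_N$ is the restriction of $K_Y \otimes \det(E \otimes H^D) \cong H^{2nD}$, which is ample.
\end{proof}

\begin{remark} \label{sharp}
Let $M \to N$ be any birational morphism of smooth projective $n$-folds. The inequality $\cat M \geq \cat N$ holds in each of the following cases.
\begin{enumerate}
\item If $n \leq 2$, it holds by Rudyak's theorem in real dimension at most four \cite{Rud17}.
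\item If $\cat N = 2n$, the obstruction argument in the proof of Theorem~\ref{main} shows that $\cat M = 2n$.
\item If $N$ is simply connected, then $\cat N \leq n$ by \ref{cat_facts}(\ref{cat:dim}), while the powers of an ample class give $\cat M \geq n$.
\end{enumerate}
So the range of dimensions and the value of $\cat N$ in Theorem~\ref{main} cannot be improved. The value of $\cat M$ exceeds by one the lower bound valid for all smooth projective $n$-folds.
\end{remark}

\begin{remark}
The blow-up in Theorem~\ref{main} contracts rational curves on which $c_1(M)$ has degree one. Hence the stable normal bundle of $M$ is not pulled back from $N$, and the results on normal maps in \cite{DSc20} do not apply. These curves map isomorphically onto the factor $\BP^1$ in \eqref{eq:koszul}. They represent the cell of the Koszul object that kills $\eta$.
\end{remark}

\end{document}
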